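\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{url}
\usepackage{hyperref}
\hypersetup{colorlinks=true, citecolor=blue}
\usepackage[lite]{amsrefs}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\nvol}{\widehat{\operatorname{vol}}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\mld}{\operatorname{mld}}
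\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{conj}[equation]{Conjecture}

\begin{document}

\title[Multiplicity and Noether's bound for klt singularities]{Sharp upper bound on the multiplicity and Noether's degree bound for klt singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $d$-dimensional klt singularity with local volume $\nvol$ has multiplicity at most $(d^d/\nvol)^{d-1}$, with equality exactly for the cyclic quotient singularities $\frac1r(1,\dots,1)$. This follows from a sharp interpolation theorem for K-semistable log Fano cones, whose bounds do not involve the dimension. In particular, on a cone of volume density $\theta$, the homogeneous functions of positive weight at most $1/\theta$ cut out the vertex. For a quotient by a finite group $G$, this is the classical degree bound $|G|$.
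\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Upper bounds on the multiplicity of mild singularities grew out of the study of adjoint linear systems. Helmke \cite{Helmke97} bounded the multiplicities of log canonical centers on a smooth variety by binomial coefficients. His bounds turned out to be intrinsic: a singularity of dimension $d$ and embedding dimension $e$ has multiplicity at most $\binom{e-1}{d-1}$ if it is rational, by Huneke--Watanabe \cite{HW15}, and at most $\binom{e}{d}$ if it is Du Bois, by Park \cite{Park25}. Conversely, Abhyankar's inequality $e\le \mult_xX+d-1$ holds for Cohen--Macaulay singularities. For klt singularities of fixed dimension, these results therefore show that bounding the multiplicity and bounding the embedding dimension are equivalent problems. In birational geometry and moduli theory neither number is given in advance, and one wants to bound both by a numerical invariant.

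The natural invariant is the local volume of Li \cite{Li18}. For a closed point $x$ of a $d$-dimensional klt pair $(X,\Delta)$, the local volume and the \emph{volume density} are
$$
\nvol(x,X,\Delta):=\inf_v A_{X,\Delta}(v)^d\vol(v),\qquad \theta(x):=\frac{\nvol(x,X,\Delta)}{d^d}\in(0,1],
$$
where $v$ runs over the valuations centered at $x$. For example, the quotient of $\A^d$ by a finite group $G\subset \mathrm{GL}_d(\C)$ without pseudo-reflections has density $1/|G|$. Our main theorem gives the optimal bound for the multiplicity in terms of this invariant.

\begin{thm}
\label{thm: multiplicity}
Let $x\in(X,\Delta)$ be a klt singularity of dimension $d\ge2$. Then
$$
\mult_xX\le \left(\frac{d^d}{\nvol(x,X,\Delta)}\right)^{d-1}=\theta(x)^{1-d}.
$$
Equality holds if and only if $\Delta=0$ near $x$ and $x\in X$ is analytically isomorphic to the cyclic quotient singularity $\frac1r(1,\dots,1)$ for some integer $r\ge1$.
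\end{thm}

The existence of some upper bound depending on $d$ and the local volume follows from the boundedness theorem of Xu--Zhuang \cite{XZ24}; see Han--Liu--Qi \cite{HLQ23} for earlier cases. That argument rests on boundedness results for Fano varieties and gives no explicit value. In the other direction, Liu \cite{Liu18} proved that $\nvol(x,X,\Delta)\le \lct(X,\Delta;\fm_x)^d\mult_xX$. Combining Theorem \ref{thm: multiplicity} with the inequalities of Abhyankar and Liu, we obtain the following.

\begin{cor}
\label{cor: lct}
In the setting of Theorem \ref{thm: multiplicity}, we have
$$
\dim\fm_x/\fm_x^2\le\theta(x)^{1-d}+d-1\qquad\text{and}\qquad \nvol(x,X,\Delta)\le d^{d-1}\lct(X,\Delta;\fm_x).
$$
\end{cor}

Since $\lct(X,\Delta;\fm_x)\le\mld_x(X,\Delta)$, the second inequality strengthens the sharp comparison between local volumes and minimal log discrepancies due to Han \cite{Han26}.

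By the stable degeneration theorem \cites{Blum18,Xu20,LX18,XZ25}, every klt singularity degenerates to a K-semistable log Fano cone $(Y=\Spec R,\Gamma)$ with the same density. The ring $R=\bigoplus_{\lambda\ge0}R_\lambda$ is graded by real \emph{weights}, which we normalize so that the weight valuation has log discrepancy $d$. For $Y=\A^d/G$, the weight is the degree of an invariant polynomial. Theorem \ref{thm: multiplicity} comes from the following extension of the set-theoretic form of Noether's bound \cite{Noether15}.

\begin{thm}
\label{thm: Noether}
Let $(Y,\Gamma)$ be a K-semistable log Fano cone with vertex $o$. For every closed point $p\neq o$, there is a homogeneous function $f$ with $f(p)\ne0$ and
$$
0<\wt f\le\frac{\theta(p)}{\theta(o)}.
$$
In particular, the homogeneous functions of positive weight at most $1/\theta(o)$ vanish simultaneously only at the vertex.
\end{thm}

This is in turn a special case of an interpolation theorem. On $\A^d$, it says that $k$ points impose independent conditions on polynomials of degree $k-1$. In general, each point has to be counted with its density.

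\begin{thm}
\label{thm: interpolation}
Let $(Y=\Spec R,\Gamma)$ be a K-semistable log Fano cone with vertex $o$, and let $p_1,\dots,p_k\in Y$ be distinct closed points, possibly including $o$. Then every function on $\{p_1,\dots,p_k\}$ is the restriction of an element of $R_{\le\lambda}:=\bigoplus_{\mu\le\lambda}R_\mu$, where
$$
\lambda=\frac{\theta(p_1)+\dots+\theta(p_k)}{\theta(o)}-1.
$$
\end{thm}

Theorem \ref{thm: jets} below is a version for jets. For Fano varieties, Theorem \ref{thm: Noether} takes the following form.

\begin{cor}
\label{cor: Fano}
Let $(Z,B)$ be a K-semistable log Fano pair of dimension $n$, and let $L$ be a $\Q$-Cartier Weil divisor with $-(K_Z+B)\sim_\Q\iota L$ for some $\iota>0$. For every closed point $z\in Z$, there is an integer
$$
1\le m\le\frac{(n+1)^n}{(-K_Z-B)^n}
$$
and a member of $|mL|$ that does not contain $z$.
\end{cor}

The mere existence of such an integer $m$ is the volume bound of Fujita \cite{Fujita18} and Liu \cite{Liu18}. The corollary shows that the same ratio also controls sections. For instance, if the volume of $(Z,B)$ exceeds half that of $\P^n$, then every such $L$ is Cartier and base point free.

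As in the work of Helmke \cite{Helmke97} on Fujita's conjecture, we produce functions from multiplier ideals, and the difficulty is to exclude non-klt centers of positive dimension. We do not cut these centers down one at a time. Instead, we push a center to infinity, where it gives a homogeneous valuation that vanishes on some function of positive weight. The associated graded ring is free over the polynomial ring in that function. After removing this free variable, the convexity of the volume function yields a stronger inequality than K-semistability gives directly (Lemma \ref{lem: volume}), and a separating hyperplane finishes the argument. Differentiating a convex volume function at a minimizer goes back to Li \cite{Li17}, Li--Xu \cite{LX18} and Xu--Zhuang \cite{XZ21}, and the comparison of an ideal with its initial ideal follows de Fernex--Ein--Musta\c{t}\u{a} \cite{dFEM04}. Throughout, we work over $\C$, boundaries are effective $\Q$-divisors, and $d\ge2$.

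Noether's theorem says more than Theorem \ref{thm: Noether}, namely that the invariants of degree at most $|G|$ generate the ring of invariants. We expect the same in general.

\begin{conj}
\label{conj: generation}
The coordinate ring of a K-semistable log Fano cone of density $\theta$ is generated in weights at most $1/\theta$.
\end{conj}

We prove this only up to a factor of $d$, and up to a factor of $2$ for the separation of points and of tangent vectors on the smooth locus (Corollary \ref{cor: generation}). We do not address the conjecture of \cite{Park25}, which refines the binomial bounds by means of the minimal log discrepancy.

\section{Preliminaries}

\subsection{Local volumes and K-semistable cones}
\label{sec: cones}

Let $(X,\Delta)$ be a klt pair of dimension $d$. All valuations are real valued. We write $A=A_{X,\Delta}$ for the log discrepancy function on the space of valuations having a center on $X$. It is lower semicontinuous for the topology of pointwise convergence \cites{JM12,BdFFU15}. If $v$ is centered at a closed point $x$, we set $\fa_\rho(v):=\{f : v(f)\ge\rho\}$, define $\fa_{>\rho}(v)$ similarly, and put
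$$
\vol(v):=\lim_{\rho\to\infty}\frac{\dim\O_{X,x}/\fa_\rho(v)}{\rho^d/d!}.
$$
The limit exists \cite{Cutkosky13}. The infimum defining $\nvol(x,X,\Delta)$ is positive \cite{Li18} and is attained \cite{Blum18}. Moreover $\theta(x)\le1$, with equality if and only if $X$ is smooth at $x$ and $x\notin\Supp\Delta$ \cite{LiuXu19}*{Appendix A}.

A \emph{log Fano cone} is a $d$-dimensional klt pair $(Y=\Spec R,\Gamma)$ together with a grading $R=\bigoplus_{\lambda\in\R_{\ge0}}R_\lambda$ such that $R_0=\C$ and $\Gamma$ is invariant. Here the weights generate a finitely generated subgroup $M\subset\R$, and invariance refers to the torus $\T:=\mathrm{Hom}(M,\C^*)$. Each $R_{\le\lambda}$ is finite dimensional, so the weights form a discrete set. The vertex $o$ is defined by the elements of positive weight. The lowest weight occurring in a function defines a valuation $\wt$ centered at $o$, and we always normalize the grading by
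$$
A(\wt)=d.
$$
We call the cone \emph{K-semistable} if $\wt$ computes $\nvol(o,Y,\Gamma)$; this agrees with the usual definition by \cite{LX18}. In this case $\vol(\wt)=\theta(o)$.

\begin{thm}[Stable degeneration, \cites{Blum18,Xu20,LX18,XZ25}]
\label{thm: stable degeneration}
Let $x\in(X,\Delta)$ be a klt singularity, and let $v$ be a valuation computing its local volume, scaled so that $A(v)=d$. Then $v$ is quasi-monomial, and $R:=\bigoplus_\lambda\fa_\lambda(v)/\fa_{>\lambda}(v)$ is finitely generated. With the degeneration $\Gamma$ of $\Delta$, the pair $(\Spec R,\Gamma)$ is a K-semistable log Fano cone, and $\theta(o)=\vol(v)=\theta(x)$.
\end{thm}

\subsection{Homogeneous valuations}

Let $(Y=\Spec R,\Gamma)$ be a log Fano cone. A valuation $u$ is \emph{homogeneous} if $u(\sum f_\lambda)=\min u(f_\lambda)$ for $f_\lambda\in R_\lambda$. Every $\T$-invariant divisorial valuation is homogeneous. For a homogeneous valuation $u$ and real numbers $\beta$ and $\gamma\ge0$, the formula
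$$
(\beta\wt+\gamma u)\Big(\sum f_\lambda\Big):=\min_{f_\lambda\ne0}\big(\beta\lambda+\gamma u(f_\lambda)\big)
$$
defines a homogeneous valuation. If $u$ is an invariant divisorial valuation over $Y$ and $\beta\wt+\gamma u$ is nonnegative on $R$, then
\begin{equation}
\label{eqn: twist}
A(\beta\wt+\gamma u)=d\beta+\gamma A(u).
\end{equation}
This is standard (cf.\ \cite{LX18}), and we recall the reason. Choose rational functions $\chi^\lambda$ of weight $\lambda$, multiplicative in $\lambda\in M$. They identify $Y$ birationally with $Y'\times\T$, where $\C(Y')=\C(Y)^\T$. A homogeneous valuation is determined by its restriction to $\C(Y')$ and by the homomorphism $\zeta:M\to\R$ that records its values on the $\chi^\lambda$. A homogeneous generator of $\O_Y(r(K_Y+\Gamma))$ is the product of some $\chi^\mu$, a rational pluricanonical form on $Y'$, and the $r$-th power of the invariant volume form of $\T$. Hence the log discrepancy is $\zeta(\mu)/r$ plus a term that depends only on the restriction to $\C(Y')$. Applying this to $\wt$ gives $\mu/r=d$, and \eqref{eqn: twist} follows.

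\subsection{Multiplier ideals on cones}

We write $\J(\fc^c):=\J(Y,\Gamma;\fc^c)$, and say that $\fc^c$ is \emph{klt off the vertex} if $\fc\ne0$ and $\J(\fc^c)$ is trivial on $Y\setminus\{o\}$. If $v$ is a valuation with $A(v)<\infty$ and $v(\fc)>0$, then
\begin{equation}
\label{eqn: valuative}
v(f)>c\,v(\fc)-A(v)\qquad\text{for all } f\in\J(\fc^c).
\end{equation}
Indeed, the weak inequality is standard \cites{JM12,BdFFU15}, and $\J(\fc^c)$ does not change when $c$ is slightly increased.

\begin{lem}
\label{lem: polar}
Let $\fh\subset R$ be generated by homogeneous elements of weight at most $w$. If $\fh^c$ is klt off the vertex, then $R_\lambda\subset\J(\fh^c)$ for all $\lambda>cw-d$.
\end{lem}

\begin{proof}
Let $0\ne f\in R_\lambda$. Using an equivariant log resolution, it suffices to show that $A(u)+u(f)>c\,u(\fh)$ for every invariant divisorial valuation $u$. This holds by assumption unless $u$ is centered at $o$. In that case, let $g_1,\dots,g_N$ be homogeneous generators of $R$ of positive weight, and set
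$$
s:=\min_i\frac{u(g_i)}{\wt g_i}>0,\qquad u':=u-s\wt.
$$
Then $u'$ is nonnegative on $R$ and vanishes on some $g_i$. Its center is therefore not the vertex, so $A(u')\ge c\,u'(\fh)$. We also have $u(f)\ge s\lambda$ and $u(\fh)\le u'(\fh)+sw$. By \eqref{eqn: twist},
\[
A(u)+u(f)\ge c\,u'(\fh)+s(d+\lambda)>c\big(u'(\fh)+sw\big)\ge c\,u(\fh).\qedhere
\]
\end{proof}

For $0\ne f\in R$, we denote by $\ini f$ the homogeneous component of \emph{highest} weight. The next lemma takes the place of Nadel vanishing.

\begin{lem}
\label{lem: initial}
Let $f_1,\dots,f_s\in R_{\le w}$ be nonzero, and put $\fc:=(f_1,\dots,f_s)$ and $\fh:=(\ini f_1,\dots,\ini f_s)$. If $\fh^c$ is klt off the vertex, then
$$
R=R_{\le cw-d}+\J(\fc^c).
$$
\end{lem}

\begin{proof}
Let $\lambda_i:=\wt(\ini f_i)$. Approximating the inclusion $M\subset\R$ by a rational homomorphism and clearing denominators, we find $\eta:M\to\Z$ which is positive on the positive weights of $R$, and such that $\eta(\lambda)<\eta(\lambda_i)$ for every other weight $\lambda$ occurring in $f_i$. Grade $R[t]$ by giving $R_\lambda$ the degree $\eta(\lambda)$ and $t$ the degree $1$. The elements
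$$
F_i:=\sum_\lambda t^{\eta(\lambda_i)-\eta(\lambda)}f_{i,\lambda}
$$
are homogeneous, and hence so is $\J':=\J(Y\times\A^1,\Gamma\times\A^1;(F_1,\dots,F_s)^c)$. Over $t\ne0$, the one-parameter subgroup $\eta$ identifies this family with the constant family defined by $\fc$. Thus $\J'$ restricts to $\J(\fc^c)$ at $t=1$. At $t=0$, the restriction theorem \cite{Laz04}*{Theorem 9.5.13} shows that the restriction of $\J'$ contains $\J(\fh^c)$.

Let $h\in R_\lambda$ with $\lambda>cw-d$. By Lemma \ref{lem: polar}, there is a homogeneous $F\in\J'$ of degree $\eta(\lambda)$ with $F|_{t=0}=h$. Setting $t=1$, we see that $h$ is congruent modulo $\J(\fc^c)$ to a sum of homogeneous elements of smaller degree. We conclude by induction on $\eta(\lambda)$.
\end{proof}

\section{A volume inequality for centers of positive dimension}
\label{sec: volume}

In this section and the next, $(Y=\Spec R,\Gamma)$ is a K-semistable log Fano cone and $\theta:=\theta(o)$.

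We call a homogeneous valuation $u$ \emph{admissible} if it is nonnegative on $R$, vanishes on some homogeneous element of positive weight, and satisfies
\begin{equation}
\label{eqn: admissible}
A(\beta\wt+\gamma u)\le d\beta+(d-1)\gamma\qquad\text{for all }\beta,\gamma\ge0.
\end{equation}
By \eqref{eqn: twist}, an invariant divisorial valuation with log discrepancy $d-1$ is admissible, provided that its center is not the vertex. For $\beta>0$ and $\gamma\ge0$, the valuation $\beta\wt+\gamma u$ is centered at $o$, and we set
$$
G_u(\beta,\gamma):=\beta\cdot\vol(\beta\wt+\gamma u).
$$
This function is homogeneous of degree $1-d$, and $G_u(1,0)=\theta$.

Let $g$ be any homogeneous element of weight $b>0$ with $u(g)=0$. The ring $\operatorname{gr}_uR$ is a domain, bigraded by the weight and the value of $u$. It is therefore a free module over $\C[g]$ with a bihomogeneous basis. Lift this basis to a set $\B=\B(u,g)$ of homogeneous elements of $R$. Then $\{g^if : f\in\B,\ i\ge0\}$ is a vector space basis of $R$, and each ideal $\fa_\rho(\beta\wt+\gamma u)$ is spanned by a subset of it.

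If a counting function is asymptotic to $V\rho^d/d!$, then its Laplace--Stieltjes transform is asymptotic to $Vs^{-d}$ as $s\to0^+$. Summing the geometric series in $i$, we obtain
\begin{equation}
\label{eqn: Laplace}
G_u(\beta,\gamma)=\lim_{s\to0^+}\frac{s^{d-1}}{b}\sum_{f\in\B}\exp\big(-s(\beta\wt f+\gamma u(f))\big).
\end{equation}
By H\"older's inequality, $\log G_u$ is convex. This is stronger than the log convexity of the volume itself.

\begin{lem}
\label{lem: volume}
If $u$ is admissible, then for all $\beta>0$ and $\gamma\ge0$ we have
$$
\vol(\beta\wt+\gamma u)\ge\frac{\theta}{\beta(\beta+\gamma)^{d-1}}.
$$
\end{lem}

\begin{proof}
By homogeneity, it suffices to show that $\varphi(\gamma):=\log G_u(1-\gamma,\gamma)$ is at least $\log\theta$ for $0\le\gamma<1$. K-semistability says that $A(w)^d\vol(w)\ge d^d\theta$ for every valuation $w$ centered at $o$. With \eqref{eqn: admissible}, this gives
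$$
\varphi(\gamma)\ge\log\theta+\log(1-\gamma)-d\log\Big(1-\frac\gamma d\Big)=\log\theta+O(\gamma^2).
$$
Since $\varphi(0)=\log\theta$, the right derivative of $\varphi$ at $0$ is nonnegative. As $\varphi$ is convex, it is nondecreasing.
\end{proof}

\begin{prop}
\label{prop: main}
Let $(\fb_\rho)_{\rho\in\R_{\ge0}}$ be a decreasing family of homogeneous ideals of $R$ of finite colength such that
$$
\fb_0=R,\qquad\fb_\rho\fb_\sigma\subset\fb_{\rho+\sigma},\qquad\dim R/\fb_\rho=V\rho^d/d!+o(\rho^d).
$$
Fix a real number $\tau>d-1$. For each integer $m\ge1$, let $\fh_m$ be the ideal generated by the homogeneous elements of $\fb_{dm}$ of weight less than $\tau m$. Suppose that $\fh_m^{1/m}$ is not klt off the vertex for any $m$. Then there are an admissible valuation $u$ and numbers $\beta>0$, $\gamma\ge0$ with $\tau\beta+(d-1)\gamma\le d$ and
\begin{equation}
\label{eqn: chain}
V\ \ge\ \vol(\beta\wt+\gamma u)\ \ge\ \frac{\theta}{\beta(\beta+\gamma)^{d-1}}\ \ge\ \theta\,(\tau-d+1).
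\end{equation}
If the last inequality is an equality, then $(\tau-d+1)\beta=\beta+\gamma=1$.
\end{prop}

\begin{proof}
For each $m$, an equivariant log resolution provides an invariant divisorial valuation $u_m$ whose center is not the vertex, scaled so that
$$
A(u_m)=d-1,\qquad u_m(\fh_m)\ge(d-1)m.
$$
(If $\fh_m=0$, we use any invariant prime divisor on $Y$.) Each $u_m$ vanishes on one of finitely many homogeneous generators of $R$. Hence there is a generator $g$ of positive weight with $u_m(g)=0$ for infinitely many $m$ of the form $j!$.

For $0\ne f\in R$, we have $0\le u_m(f)\le(d-1)/\lct(Y,\Gamma;f)$. By Tychonoff's theorem, the chosen valuations $u_m$ have a cluster point $u$ for pointwise convergence. It is a homogeneous valuation with $u(g)=0$. It satisfies \eqref{eqn: admissible} by \eqref{eqn: twist} and the lower semicontinuity of $A$, so it is admissible. Since $\fh_l^{m/l}\subset\fh_m$ whenever $l$ divides $m$, we have
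\begin{equation}
\label{eqn: limit valuation}
u(\fh_l)\ge(d-1)l\qquad\text{for all } l\ge1.
\end{equation}

Now consider the additive semigroup
$$
\Sigma:=\{(\wt f,\rho,u(f)) : \rho\ge0,\ 0\ne f\in\fb_\rho\text{ homogeneous}\}\subset\R^3.
$$
The closure $C$ of $\bigcup_l\frac1l\Sigma$ is a convex cone. It does not meet the open convex set
$$
\Omega:=\{(\lambda,\rho,y) : \lambda<\tau,\ \rho>d,\ y<d-1\}.
$$
Indeed, a point of $\Omega\cap\frac1l\Sigma$ would give an element $f\in\fh_l$ with $u(f)<(d-1)l$, contrary to \eqref{eqn: limit valuation}. So there is a nonzero linear form $\beta\lambda-\alpha\rho+\gamma y$ which is nonnegative on $C$ and nonpositive on $\Omega$. The second condition means that $\alpha,\beta,\gamma\ge0$ and $\tau\beta+(d-1)\gamma\le d\alpha$. In particular $\alpha>0$, and we may take $\alpha=1$. The first condition then gives
$$
\beta\wt f+\gamma u(f)\ge\rho\qquad\text{for every nonzero homogeneous } f\in\fb_\rho.
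$$
Since $\fb_1$ contains a power of $g$, we must have $\beta>0$. Thus $\fb_\rho\subset\fa_\rho(\beta\wt+\gamma u)$, which proves the first inequality of \eqref{eqn: chain}.

The second inequality is Lemma \ref{lem: volume}. For the third, the $d$ positive numbers
$$
(\tau-d+1)\beta,\quad\beta+\gamma,\quad\dots,\quad\beta+\gamma
$$
have sum $\tau\beta+(d-1)\gamma\le d$. Their product is therefore at most $1$, with equality only if each of them equals $1$.
\end{proof}

\section{Proofs of Theorems \ref{thm: Noether} and \ref{thm: interpolation}}
\label{sec: interpolation}

We prove the following more general statement.

\begin{thm}
\label{thm: jets}
Let $p_1,\dots,p_k\in Y$ be distinct closed points. For each $i$, let $v_i$ be a valuation centered at $p_i$ with $A(v_i)<\infty$, and let $c_i\ge0$. Put
$$
V:=\sum_{i=1}^k\Big(\frac{A(v_i)+c_i}{d}\Big)^d\vol(v_i).
$$
Then the natural map $R_{\le V/\theta-1}\to\bigoplus_i\O_{Y,p_i}/\fa_{>c_i}(v_i)$ is surjective.
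\end{thm}

\begin{proof}
Rescaling each pair $(v_i,c_i)$, we may assume that $A(v_i)+c_i=d$. Set
$$
\fq_\rho:=\{f\in R : v_i(f)\ge\rho\text{ for all } i\},
$$
and let $\fb_\rho$ be the ideal spanned by the elements $\ini f$ with $0\ne f\in\fq_\rho$. Every nonzero homogeneous element of $\fb_\rho$ has this form, and $\dim R/\fb_\rho=\dim R/\fq_\rho$. Hence the family $(\fb_\rho)$ is as in Proposition \ref{prop: main}, with $V=\sum\vol(v_i)$.

Let $\tau>d-1+V/\theta$. Then \eqref{eqn: chain} cannot hold, so $\fh_m^{1/m}$ is klt off the vertex for some $m$. Choose $f_1,\dots,f_s\in\fq_{dm}$ whose initial forms generate $\fh_m$ and have weight less than $\tau m$. Put $\fc:=(f_1,\dots,f_s)$. By Lemma \ref{lem: initial},
\begin{equation}
\label{eqn: surjection}
R=R_{\le\tau'-d}+\J(\fc^{1/m})\qquad\text{for some }\tau'<\tau.
\end{equation}
By \eqref{eqn: valuative}, every $f\in\J(\fc^{1/m})$ satisfies $v_i(f)>d-A(v_i)=c_i$ for all $i$. By the Chinese remainder theorem, $R_{\le\tau'-d}$ therefore surjects onto $\bigoplus_i\O_{Y,p_i}/\fa_{>c_i}(v_i)$. Since the weights form a discrete set, the theorem follows by letting $\tau$ decrease to $d-1+V/\theta$.
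\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: interpolation}]
Apply Theorem \ref{thm: jets} with $c_i=0$ and with $v_i$ computing the local volume at $p_i$. Then $V=\sum\theta(p_i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: Noether}]
Apply Theorem \ref{thm: interpolation} to the two points $o$ and $p$, so that $\lambda=\theta(p)/\theta(o)$. We obtain $f\in R_{\le\lambda}$ with $f(o)=0$ and $f(p)=1$. Some homogeneous component of $f$ of positive weight does not vanish at $p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: Fano}]
Let $d=n+1$, let $Y=\Spec\bigoplus_{m\ge0}H^0(Z,mL)$, and let $\Gamma$ be the cone over $B$. The valuation defined by the degree $m$ has log discrepancy $\iota$ and volume $L^n$. It computes the local volume at the vertex, because $(Z,B)$ is K-semistable \cites{Li17,LX20}. Thus $H^0(Z,mL)$ has weight $md/\iota$, and $\theta=\iota(-K_Z-B)^n/d^d$. Theorem \ref{thm: Noether}, applied at a point $p\ne o$ over $z$, gives a section of $mL$ whose divisor misses $z$, with $0<md/\iota\le1/\theta$. This is the asserted bound.
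\end{proof}

\begin{cor}
\label{cor: generation}
The functions in $R_{\le2/\theta-1}$ separate the points of $Y$, and they separate tangent vectors at every smooth point of $Y\setminus\Supp\Gamma$. The ring $R$ is generated in weights at most $\max\{1/\theta,\ d/\theta-d\}$.
\end{cor}

\begin{proof}
The assertion on points follows from Theorem \ref{thm: interpolation}. Given a nonzero tangent vector at a smooth point outside $\Supp\Gamma$, choose local coordinates in which it is $\partial/\partial z_d$. Let $v_1$ be the monomial valuation with weights $(1,\dots,1,\frac12)$, and let $c_1=\frac12$. Then $V=2$ and $\fa_{>c_1}(v_1)=(z_1,\dots,z_{d-1},z_d^2)$, so Theorem \ref{thm: jets} applies.

Finally, let $\fh$ be generated by the homogeneous elements of positive weight at most $1/\theta$. It is cosupported at $o$ by Theorem \ref{thm: Noether}. Lemma \ref{lem: polar} and Skoda's theorem \cite{Laz04}*{Section 9.6} give $R_\lambda\subset\J(\fh^d)\subset\fh$ for $\lambda>d/\theta-d$. If also $\lambda>1/\theta$, then $R_\lambda\subset\fm_o^2$.
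\end{proof}

\section{Proof of Theorem \ref{thm: multiplicity}: the inequality}
\label{sec: inequality}

Let $x\in(X,\Delta)$ be a klt singularity, and let $v$ and $(Y=\Spec R,\Gamma)$ be as in Theorem \ref{thm: stable degeneration}. Write $\theta:=\theta(x)$ and $W:=1/\theta$, and let $\fa_\lambda:=\fa_\lambda(v)\subset\O_{X,x}$. We claim that there is a constant $C$ such that
\begin{equation}
\label{eqn: containment}
\fa_{Wk+C}\subset\fm_x^k\qquad\text{for all } k\ge1.
\end{equation}

Choose $f_1,\dots,f_s\in\fm_x$ whose classes form a homogeneous basis of $\bigoplus_{0<\lambda\le W}R_\lambda$. By Theorem \ref{thm: Noether} and the graded Nakayama lemma, $R$ is a finite module over the subalgebra that these classes generate. Let $C$ bound the weights of a set of homogeneous module generators. For $\lambda\ge Wk+C$, every element of $R_\lambda$ is then a linear combination of products of a module generator with a monomial of degree at least $k$ in the classes of the $f_i$. Hence $\fa_\lambda\subset\fm_x^k+\fa_{>\lambda}$.

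The values of $v$ on $\O_{X,x}$ form a discrete set, so iteration gives $\fa_{Wk+C}\subset\fm_x^k+\fa_\mu$ for every $\mu$. Since $v$ is quasi-monomial, Izumi's inequality (see \cite{Li18}) gives $\fa_\mu\subset\fm_x^k$ for $\mu\gg0$. This proves \eqref{eqn: containment}. Comparing colengths, we obtain
$$
\mult_xX\le W^d\vol(v)=\theta^{1-d}.
$$

Applied to the powers of a function, \eqref{eqn: containment} also gives an Izumi inequality with optimal constant: every valuation $w$ centered at $x$ satisfies $w\ge\theta\,w(\fm_x)\,v$ on $\O_{X,x}$.

\section{Proof of Theorem \ref{thm: multiplicity}: the case of equality}
\label{sec: equality}

The singularities $\frac1r(1,\dots,1)$ attain the bound; see Section \ref{sec: examples}. Conversely, keep the notation of Section \ref{sec: inequality} and assume that $\mult_xX=\theta W^d$.

\subsection{The weights of the cone}

We first show that
\begin{equation}
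\label{eqn: gap}
R_\lambda=0\qquad\text{for }0<\lambda<W.
\end{equation}
Otherwise there is $f\in\fm_x$ with $v(f)=W-\delta$ for some $\delta>0$. By \eqref{eqn: containment}, multiplication by $f^k$ embeds $\fa_{Wk+C}/\fa_{(W+\delta)k+C}$ into $\fm_x^{2k}/\fa_{2Wk+C}$. Counting dimensions gives
$$
2^d\mult_xX\le\theta\big((2W)^d-(W+\delta)^d+W^d\big)<2^d\theta W^d,
$$
a contradiction.

By \eqref{eqn: gap} and Theorem \ref{thm: Noether}, every closed point $p\ne o$ has $\theta(p)=1$, and some element of $R_W$ is nonzero at $p$. Thus $Y\setminus\{o\}$ is smooth and $\Gamma=0$. In particular, $\Delta=0$ near $x$. Moreover $R$ is finite over $\C[R_W]$, so every weight is a rational multiple of $W$. Therefore
$$
M=\tfrac Wj\,\Z
$$
for some integer $j\ge1$, and $\T=\C^*$. The main point is to prove that $j=1$.

\subsection{Extremal valuations}

Call an admissible valuation $u$ \emph{extremal} if $G_u(1-\gamma,\gamma)\le\theta$ for some $0<\gamma<1$.

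Such a valuation exists. To see this, fix $p\ne o$ and consider the family $(\fb_\rho)$ from the proof of Theorem \ref{thm: jets}, with $v_1=\wt$, $v_2=\ord_p$ and $c_1=c_2=0$. It has $V=\theta+1$. Take $\tau=d+W$. If some $\fh_m^{1/m}$ were klt off the vertex, then \eqref{eqn: surjection} would give a function of weights less than $W$ that separates $o$ and $p$. This contradicts \eqref{eqn: gap}, so Proposition \ref{prop: main} applies. Since $V=\theta(\tau-d+1)$, equality holds throughout \eqref{eqn: chain}. Hence $\beta=1/(W+1)$, $\gamma=1-\beta$ and $G_u(\beta,\gamma)=\beta V=\theta$.

\begin{lem}
\label{lem: extremal}
Let $u$ be extremal. Then every homogeneous $f\in R$ with $u(f)\le1$ has weight in $W\Z$.
\end{lem}

\begin{proof}
The center of $u$ is not the vertex, so there is $g\in R_W$ with $u(g)=0$. Let $\B=\B(u,g)$, and fix $\epsilon>0$. Let $\fd_m$ be the ideal generated by the homogeneous elements $f$ with $u(f)\ge m$ and $\wt f\le(1+\epsilon)m$. These ideals form a graded sequence. Put $I_m:=[(1+\epsilon/2)m,(1+\epsilon)m]$.

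\smallskip
\emph{Step 1: all but $o(m^{d-1})$ of the elements of $\B$ with weight in $I_m$ belong to $\fd_m$.} Let $\gamma$ be as in the definition of extremality, and put $w:=(1-\gamma)\wt+\gamma u$. By \eqref{eqn: Laplace} and Lemma \ref{lem: volume},
$$
\lim_{m\to\infty}\frac{1}{Wm^{d-1}}\sum_{f\in\B}\Big(e^{-\frac{w(f)}{2m}}-e^{-\frac{\wt f}{2m}}\Big)^2=G_u(1-\gamma,\gamma)+G_u(1,0)-2G_u\big(1-\tfrac\gamma2,\tfrac\gamma2\big)\le0.
$$
If $\wt f\in I_m$ and $u(f)<m$, then $\wt f-w(f)\ge\gamma\epsilon m/2$. The summand of such an $f$ is therefore bounded below by a positive constant independent of $m$. This proves Step 1.

\smallskip
\emph{Step 2: for every closed point $q\ne o$ with $g(q)=0$, we have $\inf_m\ord_q(\fd_m)/m=0$.} Suppose not. Then for all small $\delta>0$, we have $\fd_m\subset\fm_q^{\lfloor\delta m\rfloor}$ for all $m$. The space
$$
Q_m:=R/\big((g)+\fm_q^{\lfloor\delta m\rfloor}\big)
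$$
has dimension at least a positive constant times $m^{d-1}$ for large $m$. It is spanned by the monomials of degree at most $\delta m$ in a fixed set of homogeneous generators of $R$. This remains true after multiplying the monomials by a fixed power of an element $g'\in R_W$ with $g'(q)\ne0$. For $\delta$ small and $m$ large, a suitable power moves all their weights into $I_m$. Since $g=0$ in $Q_m$, it follows that $Q_m$ is spanned by the elements of $\B$ with weight in $I_m$. Step 1 now gives $\dim Q_m=o(m^{d-1})$, a contradiction.

\smallskip
\emph{Step 3: for $\lambda>W$, we have $R_\lambda\subset(g)+\fa_{>1}(u)$.} Since $Y\setminus\{o\}$ is smooth, Step 2 shows that the asymptotic multiplier ideal $\J(\fd_\bullet^{d+W})$ is trivial along $\{g=0\}\setminus\{o\}$. Choose $m$ large and divisible enough that this ideal equals $\J(\fd_m^c)$, where $c:=(d+W)/m$. Put $a:=\lceil m/W\rceil$ and $\fh:=\fd_m+(g^a)$. Then $\fh^c$ is klt off the vertex, and $\fh$ is generated in weights at most $(1+\epsilon)m$. By Lemma \ref{lem: polar},
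$$
R_\lambda\subset\J(\fh^c)\qquad\text{for }\lambda>(1+\epsilon)(d+W)-d.
$$
On the other hand, the summation formula on normal $\Q$-Gorenstein varieties \cite{Takagi06}*{Theorem 3.2} gives
$$
\J(\fh^c)=\sum_{c_1+c_2=c}\J\big(\fd_m^{c_1}\,(g^a)^{c_2}\big).
$$
A term with $c_2\ge W/m$ lies in $(g)$. In every other term $c_1>d/m$, and the term lies in $\fa_{>1}(u)$ by \eqref{eqn: valuative}, because $A(u)\le d-1$. Letting $\epsilon\to0$ proves Step 3.

\smallskip
Now let $f$ be homogeneous with $u(f)\le1$. If $\wt f>W$, write $f=gf'+f''$ with $f'$ homogeneous of weight $\wt f-W$ and $u(f'')>1$. Then $u(f')=u(f)$. Repeating this, we reach a nonzero homogeneous element of weight at most $W$. By \eqref{eqn: gap}, its weight is $0$ or $W$.
\end{proof}

\subsection{Identification of the singularity}

Let $u$ be an extremal valuation, and let $\ell$ be the closure of a one-dimensional $\C^*$-orbit contained in its center. Choose $g\in R_W$ that does not vanish identically on $\ell$. Every homogeneous function that does not vanish identically on $\ell$ has value $0$ under $u$, and so has weight in $W\Z$ by Lemma \ref{lem: extremal}. Hence the coordinate ring of $\ell$ is $\C[g]$.

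Let $u':=\ord_\ell$ be the order of vanishing along $\ell$. It is admissible, since $A(u')=d-1$. The number of elements $f\in\B(u',g)$ with $u'(f)=y$ is the rank of $\operatorname{gr}^y_{u'}R$ over $\C[g]$, which is $\binom{y+d-2}{d-2}$. Consequently
$$
\lim_{s\to0^+}\frac{s^{d-1}}{W}\sum_{f\in\B(u',g)}e^{-su'(f)}=\frac1W=\theta.
$$
Together with \eqref{eqn: Laplace} and $G_{u'}(1,0)=\theta$, the Cauchy--Schwarz inequality gives $G_{u'}(\frac12,\frac12)\le\theta$. So $u'$ is extremal as well.

By Lemma \ref{lem: extremal}, the subgroup $\mu_j\subset\C^*$ acts trivially on $R/\fa_{>1}(u')$. It therefore fixes a point of $\ell\setminus\{o\}$ and acts trivially on the tangent space there. A finite group with this property acts trivially on $Y$. Since $\T$ acts faithfully, $j=1$.

It follows that $\C^*$ acts freely on the smooth variety $Y\setminus\{o\}$. Thus $E:=\operatorname{Proj}R$ is smooth, and $R=\bigoplus_kH^0(E,kL)$ for an ample line bundle $L$, where $H^0(E,kL)$ has weight $kW$. The identities $\vol(\wt)=1/W$ and $A(\wt)=d$ become
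$$
L^{d-1}=W^{d-1},\qquad-K_E\sim_\Q\frac dW\,L.
$$
Hence $(-K_E)^{d-1}=d^{d-1}$. The Fano manifold $E$ is K-semistable because $\wt$ computes the local volume \cite{Li17}. By the equality case of Fujita's volume bound \cite{Fujita18}, we have $E\cong\P^{d-1}$. Then $r:=W$ is an integer and $L=\O(r)$.

So $R$ is the $r$-th Veronese subring of a polynomial ring, and it is generated by $R_r$. The proof of \eqref{eqn: containment} now applies with $C=0$ and gives $\fa_{rk}=\fm_x^k$. Therefore the blow-up of $X$ at $x$ has exceptional Cartier divisor $\P^{d-1}$ with normal bundle $\O(-r)$, and it is smooth along this divisor. We have $H^1(\P^{d-1},\O(rk))=H^1(\P^{d-1},T_{\P^{d-1}}(rk))=0$ for all $k\ge1$. By Grauert's criterion \cite{Grauert62}*{\S4}, an analytic neighborhood of the exceptional divisor is isomorphic to a neighborhood of the zero section of $\O(-r)$. Hence $x\in X$ is analytically isomorphic to $\frac1r(1,\dots,1)$. This completes the proof of Theorem \ref{thm: multiplicity}.

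\section{Boundary examples}
\label{sec: examples}

Let $Y=\frac1r(1,\dots,1)$ be the cone over $(\P^{d-1},\O(r))$. It is K-semistable, and the weight of a function is its degree on $\A^d$. We have
$$
\theta(o)=\frac1r,\qquad\mult_oY=r^{d-1},\qquad\lct(Y;\fm_o)=\frac dr.
$$
So equality holds in Theorem \ref{thm: multiplicity} and in the second inequality of Corollary \ref{cor: lct}. The smallest positive weight is $r$, so equality holds in Theorem \ref{thm: Noether} at every point. Now take the vertex together with $k$ further points on one ruling. The coordinate ring of the ruling is a polynomial ring in one variable of weight $r$, so interpolation at these points requires weight $kr$. This is the value given by Theorem \ref{thm: interpolation}. Thus all three theorems are sharp for every $d$ and $r$.

Theorem \ref{thm: Noether} is also sharp at points of density less than $1$. Let $Y=\A^d$ and $\Gamma=\sum(1-a_i)\{x_i=0\}$, with rational numbers $0<a_i\le1$. This is a K-semistable cone with $\wt x_i=1/a_i$ and $\theta(o)=a_1\cdots a_d$. A point $p\ne o$ on the $i$-th axis has $\theta(p)/\theta(o)=1/a_i$, which is the smallest positive weight of a homogeneous function that is nonzero at $p$.

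Finally, the multiplicity does not bound the density from below. The product of an $A_{k-1}$ surface singularity with $\A^{d-2}$ has multiplicity $2$ and density $1/k$ for every $k\ge2$.

\end{document}
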